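# Shepp's covering criterion for lacunary sequences and expanding maps

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a necessary and sufficient condition for shrinking balls, centred along a typical lacunary sequence or a typical orbit of an expanding map, to cover a given set infinitely often. It holds in every dimension and for all non-increasing radii. In particular, for every real lacunary sequence $(q_n)$ and almost every $x$, arcs centred at $q_nx$ cover the circle infinitely often exactly when Shepp's series diverges. The same proof gives Kahane's capacity criterion for independent balls in all dimensions. We also show that this criterion fails for some singular distributions in the plane.

## 1. Introduction

Dvoretzky [D] asked when arcs of lengths $l_n\downarrow0$ with independent uniform centres cover every point of the circle infinitely often. Shepp [S] proved that this happens almost surely if and only if
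$$\sum_n n^{-2}\exp(l_1+\dots+l_n)=\infty. \tag{1}$$
Kahane [K] characterised by a capacity the compact subsets of the circle that are covered. He also treated homothetic simplices in higher dimensions. Anttila and Myllyoja [AM] extended the capacity criterion to arbitrary distributions on the line and left higher dimensions open. Zhou [Z] recently found the criterion for covering the whole torus $\mathbb T^d$ by Euclidean balls with independent uniform centres.

Much less is known for dependent centres. Fan, Schmeling and Troubetzkoy [FST] found the critical exponent for polynomial radii along orbits of the doubling map. Liao and Seuret [LS] did so for expanding Markov maps. For centres $q_nx$ with $q_{n+1}/q_n\ge\lambda>1$, the best result I know is due to Hauke, Shubin, Stefanescu and Zafeiropoulos [HSSZ]. For almost every $x$, radii $C/n$ cover the circle when $C\ge4000(\lfloor\log10/\log\lambda\rfloor+1)$, and radii $c/n$ do not when $c$ is small. Parts of their work also treat singular laws of $x$ and sub-lacunary sequences, which we do not consider.

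### Results

Fix any norm on $\mathbb R^d$. Let $|y-z|$ be the induced distance on $\mathbb T^d$ and $B(y,r)$ the open ball, empty if $r\le0$. We consider three models of centres $X_n$, each with a reference measure $\mu$.

* **(L)** $X_n=q_nx \bmod \mathbb Z^d$, where $x$ is uniform on $[0,1]^d$ and the $q_n>0$ are real with $q_{n+1}/q_n\ge\lambda>1$. Here $\mu$ is Lebesgue measure.
* **(T)** $X_n=T^nx$, where $T:\mathbb T^d\to\mathbb T^d$ is $C^2$ and $\|DT^kv\|\ge c\lambda^k\|v\|$ with $\lambda>1$. Here $x$ has law $\mu$, the invariant probability equivalent to Lebesgue measure.
* **(I)** The $X_n$ are independent with law $\mu$, whose density is bounded above and away from zero.

Given non-increasing positive radii $r_n\to0$, put
$$u_n(y,z)=\mu\big(B(y,r_n)\cap B(z,r_n)\big),\qquad H=\sum_n u_n .$$
A set has *positive capacity* if it carries a probability measure $\sigma$ of finite energy $\iint e^{H}\,d\sigma\,d\sigma$. Otherwise it has *zero capacity*. A set is *covered* if it is contained in $\limsup_nB(X_n,r_n)$.

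**Theorem 1.** *In each of the three models, let $A\subset\mathbb T^d$ be analytic. If $A$ has zero capacity, it is almost surely covered. If $A$ has positive capacity, it is almost surely not covered.*

To my knowledge this is new for (L) and (T) in every dimension, already for $2^nx$ and the whole circle. For (I) with $d\ge2$, it extends [Z] to arbitrary target sets, norms and densities as above.

**Corollary 2.** *Suppose $\mu$ is Lebesgue measure. Then $\mathbb T^d$ is almost surely covered if and only if $\int e^{H(0,z)}dz=\infty$. For $d=1$ and $l_n=2r_n$, this is Shepp's condition (1).*

**Corollary 3.**

1. *For every real lacunary sequence, every nonempty analytic $A\subset\mathbb T$, and almost every $x$,*
$$\sup_{y\in A}\ \liminf_{n\to\infty}n\,\|q_nx-y\|=\tfrac12\dim_HA,$$
*where $\|\cdot\|$ is the distance to $\mathbb Z$. For almost every $x$, every $y$ satisfies $\|q_nx-y\|<1/(2n)$ infinitely often.*
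2. *In model (T), let $\rho$ be the invariant density. Balls of volume $\tau/n$ almost surely cover $\mathbb T^d$ if and only if $\tau\min\rho\ge1$.*

On the line, [AM] proves that zero capacity implies covering for independent centres with any law. This does not extend to the plane.

**Theorem 4.** *There are a probability measure $\mu$ on $\mathbb R^2$, radii $r_n\downarrow0$ and a compact set $A\subset\operatorname{supp}\mu$ with the following properties. The set $A$ has zero capacity, and $\sup_{y\in A}\sum_n\mu(B(y,r_n))^2<\infty$. Yet Euclidean balls with independent centres of law $\mu$ almost surely do not cover $A$.*

### Method

We start from the idea of [LS, §4], which goes back to [FST]. Visits at well-separated times are nearly independent, so a target is missed with probability exponentially small in its expected number of visits. There, this estimate is applied to all targets and gives the critical exponent. Here we apply it mainly to the few points at which visits can cluster.

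Once these points are controlled, we replace the process block by block, in Lindeberg's manner, with percolation on a tree. Lyons' theorem then applies. Trees also appear, in different ways, in [HSSZ] and [Z]. For the converse we use a stopped version of Billard's martingale [Bi].

In model (L), distant blocks need not be nearly independent. For the Erdős–Fortet sequence $q_n=2^n-1$ one has $X_{n+1}-2X_n=x$ for all $n$. The clustering points therefore depend on $x$. Section 3 deals with this.

**Conventions.** Positive constants $c,C$ may change from line to line. They never depend on indices or points. The symbol $\delta_b$ denotes a deterministic summable sequence, which may also change. Altering finitely many radii affects neither covering nor the vanishing of capacity. So we assume that $r_1<1/e$ and that balls of radius $10r_1$ lift isometrically to $\mathbb R^d$. We take $\lambda\le2$, with $\lambda=2$ in (I).

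## 2. Decoupling

Split $\{n: b^2\le n<(b+1)^2\}$ into a gap $J_b$, where $n<b^2+\sqrt b$, and the remaining block $I_b$. Put $\eta_b=b^{-10}$. All block indices below are sufficiently large.

For $j\ge1$ let $\pi_jy=jy$ in (L) and (I), and $\pi_j=T^{\lfloor\log_2j\rfloor}$ in (T). Thus $\pi_1$ is the identity, and $\pi_j$ is $j^L$-Lipschitz for a fixed $L$. Norms of functions are taken in $L^2(\mu)$.

**Lemma 5.** *There are a filtration $(\mathcal F_b)$ and $\alpha>0$ with the following properties.*

*(a) For $n\in J_b\cup I_b$ there is an $\mathcal F_b$-measurable $Y_n$ with $|X_n-Y_n|\le\eta_b$.*

*(b) For $n\ge b^2+\sqrt b$ and Borel $D$, we have $|\mathbb P(X_n\in D\mid\mathcal F_{b-1})-\mu(D)|\le\eta_b$.*

*Moreover, for $n<m$ in $I_b$ there are an $\mathcal F_{b-1}$-measurable probability $\nu_{nm}$ on $\mathbb T^d\times\mathbb T^d$ with both marginals $\mu$, and a deterministic height $h=h_{nm}\in\{2,3,\dots,\infty\}$ with $h\ge\lambda^{m-n}/2$, such that:*

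*(c) For balls $D,D'$ of radius at most $2r_1$,*
$$\mathbb P(X_n\in D,\,X_m\in D'\mid\mathcal F_{b-1})\le\nu_{nm}(D\times D')+\eta_b.$$

*(d) For $r\le r_1$, we have $\nu_{nm}(B(y,r)\times B(z,r))\le Cr^d(r^d+h^{-\alpha})$.*

*(e) If $h<\infty$, there is a deterministic measure $\omega_h$ with both marginals at most $\mu$, carried by pairs with $\pi_h\xi=\pi_h\xi'$ and $|\xi-\xi'|\ge h^{-C}$, such that for all $f,g\ge0$*
$$\int f\otimes g\,d\nu_{nm}\le\|g\|\Big(Ch^{-\alpha}\|f\|^2+\int f\otimes f\,d\omega_h\Big)^{1/2}.$$

*Proof.* **Model (I).** Take $\mathcal F_b=\sigma(X_n:n<(b+1)^2)$, $Y_n=X_n$, $\nu_{nm}=\mu\times\mu$ and $h=\infty$.

**Model (L).** Let $\mathcal F_b$ be generated by the dyadic cubes of side $\ell_b$, where
$$\tfrac12<\ell_b\,q_{(b+1)^2}\,\lambda^{\sqrt b/2}\le1 .$$
Then $\ell_{b+1}\le\ell_b/2$, and (a) holds. Put $K=(\lambda^{\sqrt b/2}/2)^{1/2}$. If $n\ge b^2+\sqrt b$, then given $\mathcal F_{b-1}$ the vector $q_nx$ is uniform on a cube of side at least $K^2$. This gives (b).

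Let $\theta=q_m/q_n$. By Dirichlet's theorem there are coprime integers $a,h$ with $1\le a\le K$ and $|a\theta-h|\le1/K$. For large $b$ we have $h>a$ and $h\ge\theta/2$. Let $s$ be uniform on $[0,1]^d$ and independent of $x$. Define $\nu_{nm}$ as the conditional law, given $\mathcal F_{b-1}$, of
$$(\xi,\xi')=(X_n+as,\ X_m+hs). \tag{2}$$
Translating $x$ by $as/q_n$ changes its conditional law by $O(1/K)$ in total variation. It moves $(X_n,X_m)$ to within $O(1/K)$ of (2). This gives (c).

Put $f^*(y)=h^{-d}\sum_{k\in(\mathbb Z/h\mathbb Z)^d}f(y+k/h)$. Averaging over the substitutions $s\mapsto s+k/h$ and using coprimality, we get
$$\int f\otimes g\,d\nu_{nm}=\int f^*\otimes g\,d\nu_{nm}.$$
For $f=1_{B(y,r)}$ we have $f^*\le C(r+1/h)^d$, which gives (d) with $\alpha=d$. For (e), use Cauchy–Schwarz and $\|f^*\|^2=\int ff^*d\mu$. The term $k=0$ is $h^{-d}\|f\|^2$, and the other terms define $\omega_h$.

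**Model (T).** We use the following standard facts [Bo, PU]. The density of $\mu$ is positive and Hölder continuous. Inverse branches of $T^k$ on small balls have uniformly bounded Jacobian distortion. There is a Markov partition whose cylinders $Z$ of length $k$ have diameter at most $C\lambda^{-k}$ and satisfy
$$|\mu(Z\cap T^{-k-i}D)-\mu(Z)\mu(D)|\le Ce^{-ci}\mu(Z)\mu(D)$$
for all Borel $D$ and $i\ge0$.

Let $\mathcal F_b$ be generated by the cylinders of length $(b+1)^2+\lfloor\sqrt b/2\rfloor$. With $k=m-n$, let $h=2^k$ and let $\nu_{nm}$ be the law of $(x,T^kx)$. Then (a)–(c) follow. Define $\alpha$ by $2^\alpha=\lambda^d$.

The images of $B(z,r_1)$ under the inverse branches of $T^k$ are disjoint and have diameter at most $C\lambda^{-k}$. The set $T^{-k}B(z,r)$ fills a proportion at most $Cr^d$ of each. Summing over the images that meet $B(y,r)$ gives (d).

For (e), argue as in (L) with the conditional expectation of $f$ given $T^k$:
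$$f^*(y)=\sum_{T^ky'=T^ky}p(y')f(y'),\qquad p(y')=\frac{\rho(y')}{\rho(T^ky')\,|\det DT^k(y')|}\le Ch^{-\alpha}.$$
Distinct points with the same image under $T^k$ are at least $h^{-C}$ apart, because $T$ is Lipschitz and locally injective. ∎

Annuli of width $O(\eta_b)$ have $\mu$-measure $O(\eta_b)$. Hence, for balls and their pairwise intersections, we may replace $X_n$ by $Y_n$ in (b) and (c) and change radii by $O(\eta_b)$. The total cost over all pairs in a block is $O(b^{-8})$. We do this without further comment.

## 3. Hitting estimates and resonances

An *affine point* is a deterministic point $\zeta_0$ or, in model (L), a random point $\zeta=\gamma x+\zeta_0\bmod\mathbb Z^d$ with $\gamma\in\mathbb R$ and $\zeta_0$ deterministic. We call $\zeta_0$ its *base*. The estimates below are uniform over affine points.

The first is our version of the big hitting probability lemma of [LS].

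**Lemma 6.** *Let $(s_n)$ be non-increasing on $I=I_{b_1}\cup\dots\cup I_{b_2}$, with $0<s_n\le n^{-0.9/d}$. For every affine point $\zeta$,*
$$\mathbb P\big(|Y_n-\zeta|\ge s_n-\eta_b\text{ for all }b_1\le b\le b_2,\ n\in I_b\big)\le C\exp\Big(-c\sum_{n\in I}s_n^d\Big).$$

*Proof.* Let $\mathcal N_b(y)$ count the $n\in I_b$ with $|Y_n-y|<s_n-2\eta_b$, and put $t_b=\sum_{I_b}s_n^d$. By Lemma 5(b)–(d),
$$\mathbb E[\mathcal N_b(y)\mid\mathcal F_{b-1}]\ge ct_b-O(b^{-8}),\qquad \mathbb E[\mathcal N_b(y)^2\mid\mathcal F_{b-1}]\le Ct_b+O(b^{-8}).$$
Apply $1_{\mathcal N\ge1}\ge2\epsilon\mathcal N-\epsilon^2\mathcal N^2$ with a small fixed $\epsilon$. This gives
$$\mathbb P(\mathcal N_b(y)=0\mid\mathcal F_{b-1})\le1-ct_b+O(b^{-8}). \tag{3}$$
Iterating (3) proves the lemma whenever $\zeta$ is, for each $b$, within $\eta_b$ of an $\mathcal F_{b-1}$-measurable point. This includes deterministic $\zeta$.

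In model (L), let $b_*$ be the least $b\ge b_1$ with $|\gamma|\le q_{b^2}$. The case just treated applies to the blocks $b\ge b_*$. It bounds the probability by $C\exp(-c\sum_{b\ge b_*}t_b)$, where sums are restricted to $[b_1,b_2]$.

If $b_*-3\ge b_1$, then $|\gamma|>q_{(b_*-1)^2}$, and so $|\gamma|\ell_{b_*-3}\ge1$. Given $\mathcal F_{b_*-3}$, the point $\zeta$ therefore has density at most $2^d$. On our event it lies in the set of $y$ with $\mathcal N_b(y)=0$ for all our blocks $b\le b_*-3$. This set is $\mathcal F_{b_*-3}$-measurable. By (3), its expected volume is at most $C\exp(-c\sum_{b\le b_*-3}t_b)$.

The two omitted blocks contribute $O(1)$ to $\sum t_b$. The better of the two bounds proves the lemma. ∎

Put
$$v_n=r_n^d,\qquad S_n=2+v_1+\dots+v_n .$$

Suppose that $v_N>N^{-0.9}$ for infinitely many $N$. For such $N$, apply Lemma 6 to the blocks inside $[N/4,N]$, with $s_n=s=\frac12N^{-0.9/d}$, at each point of an $s$-net. The balls $B(X_n,r_n)$ with $N/4\le n\le N$ fail to cover $\mathbb T^d$ with probability at most $CN\exp(-cN^{0.1})$. So $\mathbb T^d$ is almost surely covered. We check at the start of Section 5 that every set has zero capacity in this case.

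We may therefore assume that $v_n\le n^{-0.9}$ for large $n$. Then
$$\sum_{n\in J_b\cup I_b}v_n\le Cb^{-0.8},\qquad\sum_b\sum_{n\in J_b}v_n<\infty. \tag{4}$$
Comparison with an integral gives $\sum_n v_nS_n^{-3/2}<\infty$. In particular,
$$\sum_nv_nS_n^Ce^{-cS_n}<\infty. \tag{5}$$

Call a pair $n<m$ in $I_b$ *resonant* if $h_{nm}^\alpha\le S_n^2$. Each $n$ begins at most $C\log S_n$ resonant pairs. By Lemma 5(d), the other pairs of $I_b$ satisfy
$$\sum_{\text{non-resonant}}\ \sup_{y,z}\nu_{nm}\big(B(y,r_n)\times B(z,r_n)\big)\le C\sum_{n\in I_b}v_n\Big(bv_n+\frac{\log S_n}{S_n^2}\Big)\le\delta_b. \tag{6}$$

For a resonant pair, two visits can coincide near only a few points. To state this, define
$$\Delta_j(y,r)=\big\{(\xi,\xi'):\ |\pi_j\xi-\pi_j\xi'|\le4j^Lr,\ \text{ and }\xi\text{ or }\xi'\text{ lies in }B(y,r)\big\}.$$

**Lemma 7.** *Let $n<m$ in $I_b$ have height $h<\infty$, and let $j\ge1$ and $0<r\le r_1$. There is a family of at most $(hj)^C$ affine points $\zeta$ such that, for every $y$,*
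$$\nu_{nm}(\Delta_j(y,r))\le Cr^d\sum_\zeta\mathbb P(|\zeta-y|\le r\mid\mathcal F_{b-1}).$$

*Proof.* It is enough to prove this with $|\zeta-y|\le(hj)^Cr$ on the right. We can then replace each $\zeta$ by $(hj)^{C'}$ deterministic translates.

In (L), use (2) and put $\gamma=(hq_n-aq_m)/(h-a)$. Then $h\xi-a\xi'=(h-a)\gamma x$. Hence, modulo $\mathbb Z^d$,
$$j(h-a)(\xi-\gamma x)=a(j\xi'-j\xi),\qquad j(h-a)(\xi'-\gamma x)=h(j\xi'-j\xi).$$
So $(\xi,\xi')\in\Delta_j(y,r)$ forces $y$ to lie within $(hj)^Cr$ of one of the points $\gamma x+k/(j(h-a))$, $k\in\mathbb Z^d$. Given $x$, each of $\xi,\xi'$ is uniform, so $\Delta_j(y,r)$ has conditional probability at most $Cr^d$. The claim follows.

In (T), let $k=m-n$ and $G_t=\{\xi:|\pi_j\xi-\pi_jT^k\xi|\le t\}$. By invariance, $\mu(G_t)=\mu\{|\xi-T^k\xi|\le t\}$. Fix $p$ such that all iterates of order at least $p$ expand tangent vectors by a factor of at least 2. If $|\xi-T^k\xi|\le t$, then $|\xi-T^{pk}\xi|\le h^Ct$. The Jacobian of $T^{pk}-\mathrm{id}$ has absolute value between $1$ and $h^C$, so this map is a covering of degree at most $h^C$. Hence $\mu(G_t)\le h^Ct^d$.

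Take $t=4j^Lr$. The $r$-neighbourhood of $G_t$ lies in $G_{t'}$ with $t'=(hj)^Cr$. By comparing volumes, $G_t$ is covered by $(hj)^C$ balls of radius $r$. The same then holds for $T^kG_t$, with a larger $C$. Finally, $\nu_{nm}(\Delta_j(y,r))\le Cr^d$, and it vanishes unless $y$ is within $r$ of $G_t\cup T^kG_t$. ∎

We also need to know that a mild change of measure cannot move an affine point onto a prescribed target.

**Lemma 8.** *Let $Z_b$ be $\mathcal F_b$-measurable, with $0\le Z_b\le1+Cb^{-0.8}$ and $\mathbb E[Z_b\mid\mathcal F_{b-1}]=1$. Put $W=\prod_{b=b_0}^NZ_b$. For every affine point $\zeta$ with base $\zeta_0$, every $y\neq\zeta_0$ and $t>0$,*
$$\mathbb E\big[W1_{|\zeta-y|\le t}\big]\le C\big(t/|y-\zeta_0|\big)^{1/2}.$$

*Proof.* Since $\mathbb EW=1$, we may assume $|y-\zeta_0|>2t$. The event is then empty unless we are in (L) and $|\gamma|\ge c|y-\zeta_0|$. Put $\ell=\min(1,1/|\gamma|)$ and $\epsilon=t/\min(1,|\gamma|)$. Then $\epsilon\le Ct/|y-\zeta_0|$, and we may assume $\epsilon<1$.

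For this proof, take $\mathcal F_{b_0-1}$ trivial, $\ell_{b_0-1}=1$, and $Z_b=1$ for $b>N$. Let $b'$ be the last index with $\ell_{b'}\ge\ell$, and $b''$ the first with $\ell_{b''}\le\epsilon\ell$. Then $b''-b'\le2+\log_2(1/\epsilon)$.

Let $G$ be the union of the atoms of $\mathcal F_{b''}$ that meet the event. Since $|\gamma|\epsilon\ell=t$, we have $G\subset\{|\zeta-y|\le Ct\}$. Given $\mathcal F_{b'}$, the vector $\gamma x$ is uniform on a cube of side at least $\min(1,|\gamma|)$. So $\mathbb P(G\mid\mathcal F_{b'})\le C\epsilon^d$.

Integrate out the factors after $b''$, and bound those with $b'<b\le b''$ pointwise. This gives
$$\mathbb E[W1_G]\le C\epsilon^d\exp\big(C(b''-b')^{0.2}\big)\le C\epsilon^{1/2}.\qquad∎$$

## 4. Zero capacity implies covering

The complement of $\bigcup_{n\ge N}B(X_n,r_n)$ is a random compact set. By Choquet's capacitability theorem (see [M]), the probability that it meets an analytic set is the supremum of the probabilities that it meets its compact subsets. So we may assume that $A$ is compact, nonempty and of zero capacity.

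### The tree model

Consider the tree of closed dyadic cubes $Q\subset[0,1]^d$, with centres $c_Q$ and diameters $|Q|$ measured in $\mathbb R^d$. Put
$$w_b(Q)=\sum_{n\in I_b}\mu\big(B(c_Q,r_n-|Q|)\big).$$
If $Q'$ descends from $Q$, then $|c_Q-c_{Q'}|\le|Q|-|Q'|$. So $w_b$ increases down the tree. It vanishes at the root and is at most $Cb^{-0.8}$.

Fix a last block $N$, and a depth at which $|Q|\le r_{(N+1)^2}/4$. The *leaves* are the cubes of this depth that meet $A$.

*Tree step $b$* puts on each non-root cube $Q$ a Poisson number of marks with mean $w_b(Q)-w_b(\text{parent of }Q)$. It deletes every leaf at or below a marked cube. The marks are independent of each other and of $(X_n)$. Let $\widetilde U_b$ be the set of leaves that survive tree steps $b,\dots,N$.

**Lemma 9.** *For each fixed $b_1$, we have $\mathbb P(\widetilde U_{b_1}\ne\emptyset)\to0$ as $N\to\infty$.*

*Proof.* We use Lyons' theorem [Ly]. Suppose independent edge percolation on a finite rooted tree connects the root $o$ to some leaf with probability $p>0$. Then some probability $\theta$ on the leaves satisfies
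$$\sum_{Q,Q'}\frac{\theta(Q)\theta(Q')}{\mathbb P(o\leftrightarrow Q\wedge Q')}\le\frac2p,$$
where $Q\wedge Q'$ is the last common ancestor. In our model, $\mathbb P(o\leftrightarrow Q)=\exp(-\sum_{b=b_1}^Nw_b(Q))$.

Suppose the lemma fails. Then these sums are bounded along a sequence $N\to\infty$. Move the mass of each leaf to an infinite ray through it that converges to a point of $A$. Let $\tilde\sigma$ be a weak limit on the compact space of rays. Its projection $\sigma$ is a probability on $A$.

Put $w=\sum_{b\ge b_1}w_b$. For two rays, let $w(\xi,\xi')$ be the supremum of $w$ over their common cubes. Truncations of this kernel to finitely many blocks and finite depth are continuous. By weak and then monotone convergence,
$$\iint e^{w}\,d\tilde\sigma\,d\tilde\sigma<\infty.$$

Let $I=\bigcup_{b\ge b_1}I_b$ and $H_I=\sum_{n\in I}u_n$. By (4), $H-H_I$ is bounded. We claim that
$$(\sigma\times\sigma)\{H_I>t\}\le C\,(\tilde\sigma\times\tilde\sigma)\{w>t\}\qquad(t>0). \tag{7}$$
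Integrating (7) against $e^t\,dt$ shows that $\sigma$ has finite energy, a contradiction. Inequality (7) is a variable-scale form of the comparison between tree and Euclidean energies in [BP].

If $|y-z|<2r$, each chord of $B(y,r)$ parallel to $z-y$ has at least a fraction $|y-z|/(2r)$ outside $B(z,r)$. Hence $\mu(B(y,r)\setminus B(z,r))\ge c|y-z|r^{d-1}$. Comparing with the measure of an annulus, we find $c_0>0$ such that for all $y,z$ and $r\le r_1$,
$$\mu\big(B(y,r)\cap B(z,r)\big)\le\mu\big(B(y,r-c_0|y-z|)\big). \tag{8}$$

Put $G(y,s)=\sum_{n\in I}\mu(B(y,r_n-s))$ and $\varrho(y)=\sup\{s>0:G(y,s)>t\}$, with $\sup\emptyset=0$. The function $\varrho$ is 1-Lipschitz and at most $r_1$. If $H_I(y,z)>t$, then $\varrho(y)$ and $\varrho(z)$ are positive and, by (8), at least $c_0|y-z|$. They are therefore comparable.

For a ray $\xi$ with limit $y$ and $\varrho(y)>0$, let $Q(\xi)$ be its first cube with $2|Q|<\varrho(y)$. Then $|Q(\xi)|\ge\varrho(y)/4$ and
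$$w(Q(\xi))\ge G(y,2|Q(\xi)|)>t.$$
Let $a_Q=\tilde\sigma\{\xi:Q(\xi)=Q\}$. If the limits of two rays satisfy $H_I>t$, their cubes have comparable sizes and lie within a constant multiple of that size of each other. Each cube is related in this way to boundedly many cubes. Using $2a_Qa_{Q'}\le a_Q^2+a_{Q'}^2$, the left side of (7) is at most $C\sum_Qa_Q^2$. Two rays with the same cube $Q(\xi)$ have $w>t$, so (7) follows. ∎

### Replacement

*True step $b$* deletes a leaf $Q$ if $|Y_n-c_Q|<r_n-|Q|-\eta_b$ for some $n\in I_b$. Such a leaf lies in $B(X_n,r_n)$. Fix $b_0$, and let $U_b$ be the set of leaves that survive true steps $b_0,\dots,b$. The sets $U_{b_0-1}$ and $\widetilde U_{N+1}$ consist of all leaves.

Condition on $\mathcal F_{b-1}$ and on the tree steps after $b$. This fixes $V=U_{b-1}\cap\widetilde U_{b+1}$. Suppose $V\ne\emptyset$. Let $Q$ be the last common ancestor of $V$, and let $y$ be the centre of a leaf in $V$.

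Tree step $b$ deletes all of $V$ with probability at most $w_b(Q)+Cb^{-1.6}$. Indeed, a mark at or above $Q$ has probability at most $w_b(Q)$. If $V$ is a single leaf, there is no other way to delete it. Otherwise, fix two leaves of $V$ below different children of $Q$. In the absence of such a mark, both of the disjoint paths leading to them must be marked.

True step $b$ deletes all of $V$ on each of the events $\{|Y_n-c_Q|<r_n-|Q|-\eta_b\}$, $n\in I_b$. Each of them implies $X_n\in B(y,r_n)$. By Bonferroni's inequality, Lemma 5 and (6), their union has probability at least
$$w_b(Q)-\delta_b-\sum_{\text{resonant}}\nu_{nm}(\Delta_1(y,r_n)).$$
By Lemma 7, the last sum is at most
$$\Gamma_b=C\sum_{\text{resonant}}v_n\sum_\zeta\mathbb P\big(\zeta\text{ is within }r_n\text{ of the centre of a leaf of }U_{b-1}\mid\mathcal F_{b-1}\big).$$

If $\zeta$ is within $r_n$ of such a centre, one of $O(1)$ fixed translates $\zeta'$ of $\zeta$ is within $r_n/4$ of it. Since that leaf has survived, $|Y_l-\zeta'|\ge r_l/2-\eta_k$ for all $l\in I_k$ with $b_0\le k<b$. By Lemma 6 and (4), this has probability at most $C(b_0)e^{-cS_n}$. Thus
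$$\mathbb E\Gamma_b\le C(b_0)\sum_{n\in I_b}v_nS_n^Ce^{-cS_n},$$
which is summable by (5).

The variable $\Gamma_b$ is independent of the tree steps. We conclude that
$$\mathbb P(U_b\cap\widetilde U_{b+1}\ne\emptyset)-\mathbb P(U_{b-1}\cap\widetilde U_b\ne\emptyset)\le\delta_b\,\mathbb P(\widetilde U_{b+1}\ne\emptyset),$$
where $(\delta_b)$ may depend on $b_0$ but not on $N$. Summing over $b$ gives
$$\mathbb P(U_N\ne\emptyset)\le\mathbb P(\widetilde U_{b_0}\ne\emptyset)+\sum_{b=b_0}^N\delta_b\,\mathbb P(\widetilde U_{b+1}\ne\emptyset).$$
The right side tends to zero by Lemma 9 and dominated convergence. Hence $A\subset\bigcup_{n\ge b_0^2}B(X_n,r_n)$ almost surely. This holds for every large $b_0$, so $A$ is almost surely covered. ∎

## 5. Positive capacity prevents covering

Let $\sigma$ be a probability on $A$ of finite energy. After restricting and normalising $\sigma$, we may assume that $A$ is compact. Constants may now depend on $\sigma$.

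### Consequences of finite energy

Put $\varphi(t)=(\sigma\times\sigma)\{|y-z|\le t\}$. Partition the torus into cubes of diameter at most $t$ and comparable to $t$, and use $2\sigma(Q)\sigma(Q')\le\sigma(Q)^2+\sigma(Q')^2$. This gives $\varphi(Kt)\le CK^d\varphi(t)$ for $K\ge1$. In particular, $\varphi(t)\ge ct^d$ for small $t$.

If $|y-z|\le r_n$, then $u_l(y,z)\ge\kappa v_l$ for all $l\le n$, with a fixed $\kappa>0$. Finite energy therefore gives $\varphi(r_n)\le Ce^{-\kappa S_n}$. Consequently
$$S_n\le C\log(1/r_n),\qquad\sigma(B(y,Kr_n))^2\le CK^de^{-\kappa S_n}. \tag{9}$$
Since $nv_n\le S_n$, it follows that $v_n\le n^{-0.9}$ for large $n$, as promised in Section 3. Applying (9) at the last $n$ with $2r_n>|y-z|$ gives
$$H(y,z)\le C\log(C/|y-z|). \tag{10}$$

Write $H_{<n}=\sum_{l<n}u_l$ and $e_n=\iint u_ne^{H_{<n}}d\sigma\,d\sigma$. Since $\sum_n u_ne^{H_{<n}}\le e^H$, we have $\sum_ne_n<\infty$. Also
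$$\iint u_n\,d\sigma\,d\sigma\le Cv_n\varphi(2r_n)\le Cv_n\varphi(r_n)\le Ce^{-\kappa S_n}e_n. \tag{11}$$

### A stopped martingale

Fix $b_0$. In this section constants and $\delta_b$ do not depend on $b_0$. The notation $o(1)$ refers to $b_0\to\infty$, uniformly in $b\ge b_0$. Define the $\mathcal F_{b-1}$-measurable quantities
$$D_b(y)=\sum_{\substack{n<m\text{ in }I_b\\ \text{resonant}}}\ \sum_{j\le S_n^{4/\alpha}}\nu_{nm}(\Delta_j(y,r_n)),\qquad\chi_b(y)=1\Big\{\sum_{k=b_0}^bD_k(y)\le1\Big\}.$$
Let $O_b=\bigcup_{n\in I_b}B(Y_n,r_n+\eta_b)$ and $p_b(y)=\mathbb P(y\in O_b\mid\mathcal F_{b-1})$. Then $p_b(y)\le Cb^{-0.8}$. Put
$$Z_b(y)=\begin{cases}1_{y\notin O_b}/(1-p_b(y))&\text{if }\chi_b(y)=1,\\ 1&\text{otherwise,}\end{cases}\qquad W_b=\prod_{k=b_0}^bZ_k,\qquad M_b=\int W_b\,d\sigma .$$
Each $W_b(y)$ is a martingale with $W_{b_0-1}=1$, and so is $M_b$.

**Step 1: little mass is stopped.** Since $1-\chi_b\le\sum_{k\le b}D_k$,
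$$\mathbb E\int W_b(1-\chi_b)\,d\sigma\le\sum_{k\ge b_0}\int\mathbb E[W_{k-1}D_k]\,d\sigma.$$
By Lemma 7, each $n\in I_k$ contributes at most $S_n^C$ terms of the form
$$Cv_n\int\mathbb E\big[W_{k-1}(y)1_{|\zeta-y|\le r_n}\big]\,d\sigma(y).$$
Take $K=e^{\kappa S_n/(2d)}$. On $B(\zeta_0,Kr_n)$, bound the expectation by 1 and use (9). Outside this ball, Lemma 8 bounds it by $CK^{-1/2}$. So each integral is at most $Ce^{-cS_n}$. By (5),
$$\mathbb E\int W_b(1-\chi_b)\,d\sigma=o(1). \tag{12}$$

**Step 2: two-point estimates.** Summing over the resonant pairs of $I_b$, put
$$R_b(y,z)=\sum_{\text{resonant}}\Big[\nu_{nm}\big(B(y,r_n)\times B(z,r_m)\big)+\nu_{nm}\big(B(z,r_n)\times B(y,r_m)\big)\Big].$$
Lemma 5(d) gives $R_b\le C\sum_{n\in I_b}v_n$. When $\chi_b(y)=\chi_b(z)=1$, a union bound, Lemma 5 and (6) give
$$\begin{aligned}\mathbb E[Z_b(y)Z_b(z)\mid\mathcal F_{b-1}]-1&=\frac{\mathbb P(y,z\in O_b\mid\mathcal F_{b-1})-p_b(y)p_b(z)}{(1-p_b(y))(1-p_b(z))}\\ &\le\sum_{n\in I_b}u_n(y,z)+R_b(y,z)+\delta_b.\end{aligned} \tag{13}$$
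Since $\chi_b$ is non-increasing in $b$, the process
$$(W_b\chi_b)(y)\,(W_b\chi_b)(z)\,\exp\Big(-\sum_{k=b_0}^b\Big[\sum_{n\in I_k}u_n(y,z)+R_k(y,z)+\delta_k\Big]\Big) \tag{14}$$
is a supermartingale of mean at most 1.

Let $n\in I_b$ and $b_0\le k<b$. We have
$$R_k(y,z)\le2D_k(y)\quad\text{if }|\pi_jy-\pi_jz|\le2j^Lr_n\text{ for some }j\le S_{k^2}^{4/\alpha}. \tag{15}$$
Indeed, for a resonant pair $l<m$ in $I_k$, both rectangles in the definition of $R_k$ then lie in $\Delta_j(y,r_l)$.

Write $V_b=W_{b-1}\chi_b$. Using (15) with $j=1$ in (14), we get
$$\mathbb E[V_b(y)V_b(z)]\le Ce^{H_{<n}(y,z)}\qquad\text{if }|y-z|\le2r_n. \tag{16}$$

Next let $n<m$ in $I_b$ be resonant of height $h$. Let $(\xi,\xi')$ be a pair as in Lemma 5(e), and let $y\in B(\xi,r_n)$ and $z\in B(\xi',r_n)$. We claim that
$$\mathbb E[V_b(y)V_b(z)]\le Ce^{C\sqrt{S_n}}. \tag{17}$$
Since $h\le S_n^{2/\alpha}$, inequality (15) applies with $j=h$ to all blocks $k<b$ with $S_{k^2}\ge\sqrt{S_n}$. When $\chi_b(y)=1$, these blocks contribute at most 2 to $\sum_kR_k$. The earlier blocks contribute at most $C\sqrt{S_n}$.

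By (9), $r_nS_n^C\to0$ for every $C$. Hence $|y-z|\ge h^{-C}-2r_n\ge S_n^{-C'}$ for large $n$, and (10) gives $H(y,z)\le C\log S_n$. Now (17) follows from (14).

**Step 3: the variance is small.** For $n\in I_b$ put $f_n(\xi)=\int_{B(\xi,r_n)}V_b\,d\sigma$. We have $M_b-M_{b-1}=\int V_b(Z_b-1)\,d\sigma$. By (13) and Fubini's theorem,
$$\mathbb E[(M_b-M_{b-1})^2\mid\mathcal F_{b-1}]\le\delta_bM_{b-1}^2+\sum_{n\in I_b}\|f_n\|^2+2\sum_{\text{resonant}}\int f_n\otimes f_m\,d\nu_{nm}.$$
Here $\|f_n\|^2=\iint u_n(y,z)V_b(y)V_b(z)\,d\sigma\,d\sigma$. So (16) gives $\mathbb E\|f_n\|^2\le Ce_n$.

For a resonant pair, use (17), then Cauchy–Schwarz with the bound on the marginals of $\omega_h$, and then (11):
$$\begin{aligned}\mathbb E\int f_n\otimes f_n\,d\omega_h&\le Ce^{C\sqrt{S_n}}\int\sigma(B(\xi,r_n))^2\,d\mu(\xi)=Ce^{C\sqrt{S_n}}\iint u_n\,d\sigma\,d\sigma\\ &\le Ce^{C\sqrt{S_n}-\kappa S_n}e_n\le CS_n^{-2}e_n\le Ch^{-\alpha}e_n.\end{aligned}$$
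Lemma 5(e) and Cauchy–Schwarz now give
$$\mathbb E\int f_n\otimes f_m\,d\nu_{nm}\le Ch^{-\alpha/2}\sqrt{e_ne_m}\le C\lambda^{-\alpha(m-n)/2}(e_n+e_m).$$
Therefore
$$\mathbb EM_b^2\le(1+\delta_b)\,\mathbb EM_{b-1}^2+C\sum_{n\in I_b}e_n .$$
Both $\sum\delta_b$ and $\sum e_n$ converge, and $M_{b_0-1}=1$. Hence
$$\mathbb E(M_b-1)^2=o(1). \tag{18}$$

**Step 4: the gaps.** Let $n\in J_k$ with $b_0<k\le b$. Integrate out the factors after $k$, bound $Z_{k-1}Z_k$ by a constant, and apply Lemma 5(b) given $\mathcal F_{k-2}$. This yields
$$\mathbb E\big[W_b(y)1_{|Y_n-y|<r_n+\eta_k}\big]\le C(v_n+\eta_{k-1}).$$
By (4) and (12), the variable
$$\Theta_b=\int W_b(y)\Big(1-\chi_b(y)+\sum_{b_0<k\le b}\ \sum_{n\in J_k}1_{|Y_n-y|<r_n+\eta_k}\Big)d\sigma(y)$$
has expectation $o(1)$.

Suppose that $A$ lies in the union of the balls $B(X_n,r_n)$ with $(b_0+1)^2\le n<(b+1)^2$. A point $y\in A$ with $W_b(y)\chi_b(y)>0$ avoids $O_{b_0},\dots,O_b$, so it lies in a ball whose index is in a gap. Hence $M_b\le\Theta_b$. By (18), this has probability at most
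$$\mathbb P(M_b<\tfrac12)+\mathbb P(\Theta_b\ge\tfrac12)=o(1).$$
If $A$ is covered, compactness shows that this event occurs for all large $b$. Letting $b\to\infty$ and then $b_0\to\infty$, we find that $A$ is covered with probability zero. This completes the proof of Theorem 1. ∎

## 6. Proofs of the corollaries

*Proof of Corollary 2.* For Lebesgue measure, each $u_n$ is a continuous positive definite function of $y-z$. So is $e^{H_{<N}}$. By Fourier expansion, Lebesgue measure minimises its energy. Letting $N\to\infty$, we see that $\mathbb T^d$ has zero capacity exactly when $\int e^{H(0,z)}dz=\infty$. By Theorem 1, the criterion is the same as for independent uniform centres. For $d=1$ it is therefore (1), by Shepp's theorem. ∎

*Proof of Corollary 3.* Suppose the balls have volume $\tau/n$ and $\mu$ has a Hölder density $\rho$. If $2r_n>|y-z|$, then
$$u_n(y,z)=\frac\tau n\Big(\rho(y)+O(r_n^c)+O(|y-z|/r_n)\Big).$$
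Otherwise $u_n(y,z)=0$. Summing over $n$ gives
$$e^{H(y,z)}\asymp|y-z|^{-\tau d\rho(y)} .$$
Every probability on $\mathbb T^d$ has infinite energy for the kernel $|y-z|^{-d}$, because $\varphi(t)\ge ct^d$. So the torus has zero capacity if $\tau\min\rho\ge1$. If $\tau\min\rho<1$, normalised Lebesgue measure on a small ball around a minimum of $\rho$ has finite energy. This proves part 2. With $\rho=1$, it also proves the last assertion of part 1.

For $d=1$ and $\rho=1$, our capacity is the Riesz capacity of order $\tau$. By Frostman's theorem it vanishes for $\tau>\dim_HA$ and is positive for $0<\tau<\dim_HA$. Apply Theorem 1 with $r_n=\tau/(2n)$ for all rational $\tau>0$ to obtain the formula in part 1. ∎

## 7. Proof of Theorem 4

We construct the atoms of $\mu$, the radii, and nested families of closed discs in stages. Start with one disc and put $n_0=1$. Suppose that level $k-1$ consists of $G$ disjoint discs which avoid all atoms placed so far.

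Choose an odd integer $m=m_k\ge3$ with $\sqrt m\ge kG$ and $e^{-\sqrt m}\le2^{-k-2}$. Inside each disc place $N=\lceil e^m/\sqrt m\rceil$ *clusters*. A cluster with centre $o$ has atoms $o+s\theta_i$ and sites $o-s\theta_i$, where $\theta_1,\dots,\theta_m$ are the $m$-th roots of unity. Choose $s<2^{-k}$ so small that the centres are more than $10s$ from one another and from all earlier atoms.

The $i$-th site is at distance $2s$ from the $i$-th atom and is strictly closer to the other atoms of its cluster. Choose $t_k$ slightly below $2s$. As the level-$k$ discs, take tiny disjoint discs around the sites, inside the previous level. We can arrange that they avoid all atoms so far, and that the ball of radius $t_k$ around the $i$-th atom misses the $i$-th disc but contains every other disc of its cluster. Taking $s$ small also ensures $t_k<t_{k-1}$.

Give each new atom mass $1/n_k$, and use radius $t_k$ for the next $n_k$ centres, which form stage $k$. Choose $n_k>n_{k-1}$ so large that:

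* the new atoms have total mass at most $2^{-k-2}/n_{k-1}$;
* $m^2/n_k\le2^{-k}$;
* the numbers of stage-$k$ centres falling on the atoms of the various level-$k$ clusters are, jointly, within $2^{-k-2}$ in total variation of independent Poisson variables of mean $m$.

Put the remaining mass at a distant point. Let $A$ be the intersection of the levels. It is compact and lies in $\operatorname{supp}\mu$.

The atoms of levels after $k$ have total mass at most $2^{-k-2}/n_k$. So $\mu(B(y,t_k))\le m_k/n_k$ for $y\in A$, and $\sum_n\mu(B(y,r_n))^2\le1$.

Two points of $A$ in the same level-$k$ cluster satisfy $H\ge m-2$. There are $GN$ such clusters. Hence every probability on $A$ has energy at least $e^{m-2}/(GN)\ge ck$, for every $k$. So $A$ has zero capacity.

Now fix a disc of level $k-1$. The probability that none of its clusters receives exactly one stage-$k$ centre on its atoms is at most
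$$(1-me^{-m})^N+2^{-k-2}\le2^{-k-1}.$$
The probability that some stage-$k$ centre falls on an atom of a later level is at most $2^{-k-2}$. Outside these two events, the disc contains a level-$k$ disc that meets no stage-$k$ ball.

The stages are independent. Starting from level $k_0$, we thus obtain, with probability at least $1-2^{-k_0}$, nested discs whose common point avoids all balls after stage $k_0$. Letting $k_0\to\infty$ shows that $A$ is almost surely not covered. ∎

## References

[AM] R. Anttila, M. Myllyoja, *Dvoretzky covering problem for general measures*, arXiv:2601.11470.

[BP] I. Benjamini, Y. Peres, *Random walks on a tree and capacity in the interval*, Ann. Inst. H. Poincaré Probab. Statist. 28 (1992).

[Bi] P. Billard, *Séries de Fourier aléatoirement bornées, continues, uniformément convergentes*, Ann. Sci. École Norm. Sup. 82 (1965).

[Bo] R. Bowen, *Equilibrium States and the Ergodic Theory of Anosov Diffeomorphisms*, Lecture Notes in Math. 470, Springer, 1975.

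[D] A. Dvoretzky, *On covering a circle by randomly placed arcs*, Proc. Nat. Acad. Sci. USA 42 (1956).

[FST] A.-H. Fan, J. Schmeling, S. Troubetzkoy, *A multifractal mass transference principle for Gibbs measures with applications to dynamical Diophantine approximation*, Proc. London Math. Soc. 107 (2013).

[HSSZ] M. Hauke, A. Shubin, E. Stefanescu, A. Zafeiropoulos, *Circle coverings driven by arithmetic sequences: a percolation approach to Diophantine approximation and fractal intersections*, arXiv:2604.02005.

[K] J.-P. Kahane, *Recouvrements aléatoires et théorie du potentiel*, Colloq. Math. 60/61 (1990).

[LS] L. Liao, S. Seuret, *Diophantine approximation by orbits of expanding Markov maps*, Ergodic Theory Dynam. Systems 33 (2013); arXiv:1111.1081.

[Ly] R. Lyons, *Random walks, capacity and percolation on trees*, Ann. Probab. 20 (1992).

[M] I. Molchanov, *Theory of Random Sets*, Springer, 2005.

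[PU] F. Przytycki, M. Urbański, *Conformal Fractals: Ergodic Theory Methods*, Cambridge University Press, 2010.

[S] L. A. Shepp, *Covering the circle with random arcs*, Israel J. Math. 11 (1972).

[Z] Y. Zhou, *The higher-dimensional Shepp problem: an exact criterion for random ball coverings of tori*, arXiv:2609.02156.
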